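\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\title[$p$-adic transport and integral points]{$p$-adic parallel transport and integral points on families with arbitrary monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{subsection}
\newcommand{\on}{\operatorname}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qpb}{\overline{\Q}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\Inv}{\on{Inv}}
\newcommand{\codim}{\on{codim}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\et}{\mathrm{et}}

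\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}

\begin{document}

\begin{abstract}
We prove a case of the Lang--Vojta conjecture for bases of smooth projective families over number fields. If the integral points of the base are Zariski dense, then the Hodge numbers attached to each simple factor $\fs$ of the monodromy Lie algebra are concentrated in very few degrees, and the Hodge level of $\fs$ is at most $(\log\dim\fs)^{1+o(1)}$. Nothing is assumed about the monodromy group, the dimension of the base, or the semisimplicity of Galois representations. The proof follows the $p$-adic method of Lawrence and Venkatesh. Its new ingredient is an estimate for the variety of filtered Frobenius modules with a prescribed semisimplification, which can be applied to any chosen set of Hodge degrees while ignoring the others.
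\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{$p$-adic parallel transport}

The $p$-adic methods for finding rational points compare two descriptions of the fibre of a connection. Frobenius identifies the fibres at different $p$-adic points, and the Hodge filtration then moves analytically. At a global point, the filtration is also constrained by a global Galois representation. For unipotent connections the identification is Coleman integration \cite{Coleman,Besser}, and the comparison is Kim's non-abelian Chabauty method \cite{Kim}. Katz and Litt \cite{KL} describe this transport on semistable curves, with a view to making Kim's method uniform. Zehavi \cite{Zehavi} has since proved the dimension inequality on which the method rests, for pointed projective curves over $\Q$.

On curves, the finiteness obtained in this way was already known \cite{Faltings}. In higher dimension even the non-density of integral points, predicted by Lang and Vojta, is largely open. Lawrence and Venkatesh \cite{LV} showed that $p$-adic transport can reach it if the unipotent connection is replaced by a Gauss--Manin connection. Their theorem concerns families over $\Z[1/N]$. It requires full orthogonal or symplectic monodromy, together with two inequalities between the adjoint Hodge numbers and the dimension of the base. Lawrence--Sawin \cite{LS} and Kr\"amer--Maculan \cite{KM} extended the method to number fields and to subvarieties of abelian varieties, again through big monodromy theorems and numerical conditions. Baldi--Klingler--Ullmo \cite{BKU,BKU2} showed that in the setting of \cite{LV} the exceptional set can be taken independent of $N$.

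The monodromy hypothesis limits the method, because one has no control over the monodromy on the Zariski closure of the integral points. In this paper we prove a theorem that applies to every family, and hence to that closure. We work at primes of good reduction and do not use the results of \cite{KL}. We state the Diophantine results first and then descend to the linear algebra behind them.

\subsection{Integral points and Hodge numbers}\label{ss:intro}

Let $K\subset\C$ be a number field and $\cO$ a ring of $S$-integers of $K$. Let $\cX$ be a separated $\cO$-scheme of finite type whose generic fibre $X$ is smooth, quasi-projective and geometrically connected. Let $f\colon\cY\to\cX$ be smooth and projective, and fix $i\geq0$. Let $\fg$ be the Lie algebra of the Zariski closure of the monodromy group of $R^if_*\Q$ on $X(\C)$. It is semisimple \cite{Deligne}.

Each simple ideal $\fs$ of $\fg_\C$ has a Hodge grading $\fs=\bigoplus\fs^j$, where $\fs^j$ has type $(j,-j)$. This grading is given by $\on{ad}\mu$ for a unique $\mu\in\fs$. The {\em level} of $\fs$ is the largest $j$ with $\fs^j\neq0$; it is at most $i$. If $\fs$ is $\mathfrak{sl}(V)$, $\mathfrak{so}(V)$ or $\mathfrak{sp}(V)$, we call $\fs$ {\em classical}. Its {\em Hodge numbers} $h^q$ are then the multiplicities of the eigenvalues $q$ of $\mu$ on $V$. The representation $V$ need not occur in the cohomology of the family.

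\begin{theorem}[Section~\ref{ss:proof}]\label{t:main}
There is an absolute constant $C$ with the following property. Suppose that $\cX(\cO)$ is Zariski dense in $X$. Let $\fs$ be a simple ideal of $\fg_\C$, and let $L$ be the largest level of a simple ideal isomorphic to $\fs$.
\begin{enumerate}
\item\label{i:dyadic} If $\fs$ is classical, then for every $x>0$ at most $C\log^2(L+2)$ of its Hodge numbers lie in $[x,2x)$.
\item\label{i:max} If $\fs$ is classical, then
\[\max_q h^q\geq\frac{\dim V}{C\log^3(L+2)}.\]
\item\label{i:level} With $d=\max(\dim\fs,16)$, we have $L\leq C\log d\,(\log\log d)^2$.
\end{enumerate}
\end{theorem}

Here Hodge numbers are counted with repetition. Thus a few Hodge numbers of comparable size, in a single simple factor, force the integral points to be non-dense over every number field. The remaining Hodge numbers and the dimension of $X$ are irrelevant.

Since the monodromy is arbitrary, we obtain a statement with no density hypothesis.

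\begin{corollary}\label{c:components}
For any $f\colon\cY\to\cX$ as above, the conclusions of Theorem~\ref{t:main} hold for the restriction of $f$ to a desingularization of each irreducible component of the Zariski closure of $\cX(\cO)$ in $X$.
\end{corollary}

Combining the theorem with \cite{BKU} gives the strong form of the Lang--Vojta conjecture.

\begin{corollary}\label{c:strong}
Suppose that the period map of $R^if_*\Q$ has discrete fibres, that its generic Mumford--Tate group has $\Q$-simple adjoint group, and that one of the conclusions of Theorem~\ref{t:main} fails. Then there is a proper closed subvariety $E\subset X_\C$ such that, for every ring of $S'$-integers $\cO'\supset\cO$ in a number field, all but finitely many points of $\cX(\cO')$ lie in $E$.
\end{corollary}

These results fall short of what is conjectured. One expects non-density whenever $\fg\neq0$, and we do not even bound the level by an absolute constant. Our argument says nothing about Hodge numbers that grow geometrically from one degree to the next. It is also ineffective, and it gives no new uniform bound on curves.

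\subsection{Filtered Frobenius modules}

By a lemma of Faltings, the Galois representations at integral points have only finitely many semisimplifications. They are not known to be semisimple. At a suitable prime, the $p$-adic periods of the integral points therefore lie in finitely many subsets of a flag variety of the shape
\[Z\cdot U\cdot F.\]
Here $F$ is the Hodge filtration of the semisimplification, the unipotent group $U$ accounts for the unknown extension classes, and $Z$ is the centralizer of Frobenius. If the integral points are dense, the Ax--Schanuel theorem forces this set to have small codimension (Proposition~\ref{p:arithmetic}).

The usual way to bound that codimension from below subtracts $\dim Z$, which a single large Hodge number can make too large. We instead take a slice transverse to the $Z$-orbit. This turns the problem into a linear one for a smaller reductive group, and we can then project onto the part that involves only chosen Frobenius eigenvalues (Lemma~\ref{l:slice}).

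The result is that the Hodge degrees must be nearly sorted along a Galois-stable flag (Proposition~\ref{p:sorted}). The same holds at a second place above $p$, where the average Hodge degree of every constituent has the opposite sign. Proposition~\ref{p:comb} shows that these two facts are incompatible with many comparable Hodge numbers.

\subsection{Acknowledgments}

The framework is that of Lawrence and Venkatesh \cite{LV}. From them we take the use of Faltings's lemma, the choice of a prime with generic Frobenius, the constraint from purity of determinants, and the passage from $p$-adic to complex period maps. Semisimplification inside a reductive group is used as in \cite{LV,LS}. That Griffiths transversality produces atypical intersections is the idea of \cite{BKU}, and Khelifa \cite{Khelifa} has used it to bound dimensions of period images, as we do in Lemma~\ref{l:hodgebound}. The slice is modelled on Luna's \cite{Luna}. The graph estimate in Proposition~\ref{p:sorted} is a weighted form of the argument of K\H{o}v\'ari, S\'os and Tur\'an \cite{KST}.

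\part{Weights and flag varieties}

\section{Inversions}

\subsection{Definitions}

\begin{definition}
A {\em weight system} consists of a finite set $\Omega$ with an action of a finite group $W$, a $W$-invariant function $m\colon\Omega\to\Z_{>0}$, and a $(W\times W)$-invariant function $P\colon\Omega\times\Omega\to\Z_{\geq0}$ such that
\[P(\alpha,\beta)\leq m(\alpha)m(\beta)\leq P(\alpha,\beta)+P(\beta,\alpha).\]
\end{definition}

The {\em mass} of $A\subset\Omega$ is $m(A)=\sum_{\alpha\in A}m(\alpha)$. For $\nu\colon\Omega\to\Q$, let $\overline\nu(\alpha)$ be the mean of $\nu$ on the orbit $W\alpha$, and put
\[\Inv_\nu(A,B)=\sum_{\substack{\alpha\in A,\ \beta\in B\\ \nu(\alpha)>\nu(\beta)}}P(\alpha,\beta).\]

\begin{definition}
The function $\nu$ is {\em $n$-sorted} if
\begin{equation}\label{e:sorted}
\Inv_\nu(A,B)\leq 2n+5yM+2M_0\sqrt{yM}
\end{equation}
whenever $m\leq y$ on $A\cup B$, $M_0\leq M$, one of $A,B$ has mass at most $M_0$, and the other has mass at most $M$.
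\end{definition}

\subsection{Two sorted functions with opposite means}

\begin{lemma}\label{l:means}
Let $a$ and $b$ be nonempty finite lists of real numbers, whose entries are not all equal to one number. Suppose that the mean of $a$ is at least the mean of $b$. Then either at least half of the entries of $b$ are less than $\max a$, or at least half of the entries of $a$ are greater than $\min b$.
\end{lemma}

\begin{proof}
The hypotheses give $\max a>\min b$. If both alternatives fail, the mean of $b$ is greater than $(\max a+\min b)/2$ and the mean of $a$ is less than this number.
\end{proof}

\begin{proposition}\label{p:comb}
Let $\ell\geq2$. Let $\mu,\mu'$ be $n$-sorted functions on a weight system, each taking its values in an interval of length $\ell$. Suppose that $\overline{\mu'}=-\overline\mu$ and that the values of $\mu$ are congruent modulo $\Z$. Put $h^q=m(\mu^{-1}(q))$. Then for $x\geq\max(1,n/2)$, the set $J=\{q: x\leq h^q<2x\}$ has $O(\log^2\ell)$ elements, with an absolute implied constant.
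\end{proposition}

\begin{proof}
Put $k=|J|$. We may assume $k\geq1$, and we have $k\leq\ell+1$. The set $\mu^{-1}(J)$ has mass between $kx$ and $2kx$. Call an element $\alpha$ of this set {\em light} if $m(\alpha)\leq x/\ell^2$, and {\em heavy} otherwise.

\smallskip
{\em Case 1: the set $A$ of light elements has mass $M\geq kx/2$.}
Then $x\geq\ell^2$. Apply \eqref{e:sorted} to $wA$ and $w'A$ with $y=x/\ell^2$. Writing $u_+=\max(u,0)$ and $\eta=16/\sqrt k$, we obtain
\[\sum_{\alpha,\beta\in A}P(\alpha,\beta)\bigl(\nu(w\alpha)-\nu(w'\beta)\bigr)_+\leq\ell\bigl(4x+5yM+2M\sqrt{yM}\bigr)\leq\eta M^2\]
for $\nu\in\{\mu,\mu'\}$ and all $w,w'\in W$. Put $s=\overline\mu$. Average over $w$, over $w'$, or over both, and use the convexity of $u_+$. It follows that each of the four functions
\[(\mu(\alpha)-s(\beta))_+,\quad (s(\alpha)-\mu(\beta))_+,\quad (s(\alpha)-s(\beta))_+,\quad (s(\beta)-s(\alpha))_+\]
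has sum at most $\eta M^2$ over $A\times A$ when weighted by $P(\alpha,\beta)$. The last bound is the one that comes from $\mu'$. Hence
\begin{gather*}
\sum m(\alpha)m(\beta)\,|s(\alpha)-s(\beta)|\leq4\eta M^2,\\
\sum P(\alpha,\beta)(\mu(\alpha)-s(\alpha))_+\leq2\eta M^2,\qquad
\sum P(\alpha,\beta)(s(\beta)-\mu(\beta))_+\leq2\eta M^2.
\end{gather*}

Let $A_1$ be the set of $\alpha\in A$ with $\sum_{\beta\in A}P(\alpha,\beta)<m(\alpha)M/10$. Summing $P$ over $A_1\times A_1$ gives $m(A_1)^2/2\leq m(A_1)M/10$, so $m(A_1)\leq M/5$. The same bound holds for the set $A_2$ defined using $P(\beta,\alpha)$. The set $A^*=A\setminus(A_1\cup A_2)$ therefore has mass at least $3M/5$, and
\[\sum_{\alpha\in A^*}m(\alpha)|\mu(\alpha)-s(\alpha)|\leq40\eta M.\]
Consequently
\[\sum_{\alpha,\beta\in A^*}m(\alpha)m(\beta)\,|\mu(\alpha)-\mu(\beta)|\leq84\eta M^2.\]
The pairs with $\mu(\alpha)=\mu(\beta)$ have total weight at most $2xM\leq4M^2/k$, and all other pairs have $|\mu(\alpha)-\mu(\beta)|\geq1$. Thus $9/25-4/k\leq84\eta$, and $k$ is bounded.

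\smallskip
{\em Case 2: the heavy elements have mass at least $kx/2$.}
Their multiplicities lie in $O(\log\ell)$ dyadic intervals. There are at most $2k\ell^2$ heavy elements, so the number of them in a given $W$-orbit also lies in one of $O(\log\ell)$ dyadic intervals. By the pigeonhole principle there are a real number $m_0\in[1,2x)$, an integer $N\geq1$ and orbits $O_1,\dots,O_t$ with the following properties: $m_0\leq m<2m_0$ on every $O_j$; every $O_j$ contains at least $N$ elements of $\mu^{-1}(J)$; and
\[\kappa:=tNm_0/x\gg k/\log^2\ell.\]
It suffices to bound $\kappa$, so assume $\kappa\geq100$. Note that $n\leq2x\leq2tNm_0^2$.

We first bound $t$, and may assume $t\geq10$. For each $q\in J$, the function $\mu$ is identically $q$ on at most $2x/(Nm_0)=2t/\kappa$ of the orbits. Hence there are at least $2t^2/5$ unordered pairs of distinct orbits on whose union $\mu$ is not constant. Write such a pair as $(O_a,O_b)$, ordered so that $P\geq m_0^2/2$ on $O_a\times O_b$. Put $\nu=\mu$ if $\overline\mu(O_a)\geq\overline\mu(O_b)$, and $\nu=\mu'$ otherwise. In both cases Lemma~\ref{l:means} applies to the values of $\nu$ on $O_a$ and $O_b$.

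At least $t^2/10$ of the pairs share the same $\nu$ and the same alternative of the lemma. Suppose it is the first alternative; the second is symmetric. Let $A$ consist of one element of each orbit at which $\nu$ is largest. Let $B$ consist of $\lceil N/2\rceil$ elements of each orbit at which $\nu$ is smallest. Taking $y=2m_0$, $M_0=2tm_0$ and $M=2tNm_0$ in \eqref{e:sorted} gives
\[\frac{t^2Nm_0^2}{40}\leq\Inv_\nu(A,B)\leq\bigl(24tN+8t^{3/2}N^{1/2}\bigr)m_0^2.\]
So $t\leq t_0:=1280^2$.

We may now assume $\kappa\geq4t_0$. Let $A$ consist of $N$ elements of $O_1\cap\mu^{-1}(J)$. Each value of $\mu$ is taken at most $2x/m_0=2tN/\kappa\leq N/2$ times on $A$. So at least $N^2/4$ pairs in $A\times A$ have $\mu(\alpha)>\mu(\beta)$. The function $P$ is constant on $O_1\times O_1$, hence at least $m_0^2/2$ there. By \eqref{e:sorted},
\[N^2/8\leq(4t_0+20)N+8N^{3/2}.\]
Thus $N$ is bounded, and so is $\kappa<2t_0N$.
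\end{proof}

\section{Orbits in flag varieties}\label{s:orbits}

\subsection{Definitions}\label{ss:data}

In this section we work over an algebraically closed field of characteristic zero, and cocharacters may be rational. Let $G$ be $\on{SL}(V)$, $\on{SO}(V)$ or $\on{Sp}(V)$, with Lie algebra $\fs$. We fix
\begin{enumerate}
\item a connected reductive subgroup $H\subset G$, with maximal torus $T$ and Weyl group $W$; and
\item a cocharacter $\lambda$ of $G$ that centralizes $H$.
\end{enumerate}
Let $Z$ be the centralizer of $T$ in $G$, with Lie algebra $\fz$. A subscript $+$ denotes the sum of the positive weight spaces of $\lambda$. Let $U$ be the unipotent subgroup with Lie algebra $\fs_+$.

Write $V=\bigoplus_{\alpha\in\Omega}V_\alpha$ for the decomposition under $T$. Put
\[m(\alpha)=\dim V_\alpha,\qquad P(\alpha,\beta)=\dim\bigl(\on{Hom}(V_\alpha,V_\beta)/\on{Hom}(V_\alpha,V_\beta)_+\bigr).\]
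This is a weight system. Indeed, the normalizer of $T$ in $H$ commutes with $\lambda$, so $V_\alpha$ and $V_{w\alpha}$ have the same $\lambda$-weights.

A cocharacter $\mu$ of $T$ gives a function $\alpha\mapsto\langle\alpha,\mu\rangle$ on $\Omega$, which we also call $\mu$. It gives as well a descending filtration $F_\mu$ on every representation of $G$. The $G$-conjugates of $F_\mu$ form a flag variety $D$. We define
\[c(\mu)=\min_{F\in H\cdot F_\mu}\codim_D(Z\cdot U\cdot F).\]
The dimension of $Z\cdot U\cdot F$ is the generic rank of the map $Z\times U\to D$, so it is lower semicontinuous in $F$. The minimum is therefore attained on a dense open subset of $H\cdot F_\mu$.

\subsection{A slice}

Fix $\mu$. Let $H_1$ be the product of those simple factors of $H$ having a root that does not vanish on $\mu$. Then $H\cdot F_\mu=H_1\cdot F_\mu$.

\begin{lemma}\label{l:roots}
There is a linearly independent set $\Delta$ of roots of $H_1$, all negative on $\mu$, whose root subalgebras $\mathfrak{sl}_2$ generate $\on{Lie}H_1$.
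\end{lemma}

\begin{proof}
We may assume that $H_1$ is simple. Begin with a base of its root system. Suppose that some member vanishes on $\mu$. The reflections in our set generate the Weyl group, which acts irreducibly. So there are non-orthogonal members $\sigma,\sigma'$ with $\langle\sigma,\mu\rangle=0\neq\langle\sigma',\mu\rangle$. Replace $\sigma$ by its reflection $s_{\sigma'}\sigma$. This preserves linear independence, the reflection group generated and the subalgebra generated, and it lowers the number of members that vanish on $\mu$. When none remain, change signs as necessary.
\end{proof}

Say that $\alpha,\beta\in\Omega$ are {\em adjacent} if $\beta-\alpha\in\pm\Delta$ or $\beta=-\alpha$. By the linear independence of $\Delta$, two distinct elements have at most four common neighbours.

\begin{lemma}\label{l:slice}
Let $A\subset\Omega$, and let $\cE\subset A\times A$ be a set of non-adjacent pairs $(\alpha,\beta)$ with $\mu(\alpha)>\mu(\beta)$. Then
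\[c(\mu)\geq\frac12\sum_{(\alpha,\beta)\in\cE}P(\alpha,\beta)-\sum_{\alpha\in A}m(\alpha)^2.\]
\end{lemma}

\begin{proof}
Let $R\subset Z$ be the identity component of the centralizer of $H_1T$, with Lie algebra $\fr$. It is reductive, contains the image of $\lambda$, and fixes every point of $H\cdot F_\mu$. Let $\fs_\delta$ denote the $T$-weight spaces of $\fs$, and let $\fs^{<0}$ be the sum of those with $\langle\delta,\mu\rangle<0$.

Put $Y=\sum_{\sigma\in\Delta}X_\sigma$, where $X_\sigma$ is a root vector of $H_1$. Suppose that $z\in\fz$ commutes with $Y$. Separating $T$-weights, we see that $z$ commutes with each $X_\sigma$. As $z$ has weight zero, it commutes with the corresponding $\mathfrak{sl}_2$, and so lies in $\fr$. Thus $\on{ad}Y$ gives an $R$-equivariant injection
\begin{equation}\label{e:inj}
\fz/\fr\hookrightarrow\bigoplus_{\sigma\in\Delta}\fs_\sigma\subset\fs^{<0}.
\end{equation}
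Since $\exp(-\on{ad}Y)z-z\in\fs^{<0}$, an element $z\in\fz$ stabilizes $\exp(Y)F_\mu$ only if this difference vanishes, that is, only if $z\in\fr$. By semicontinuity, a general point $F_0=hF_\mu$ with $h\in H_1$ has stabilizer $\fr$ in $\fz$. Choose such an $F_0$ at which $c(\mu)$ is attained.

The subspace $\on{Ad}(h)\fs^{<0}$ is $R$-stable and maps isomorphically onto the tangent space $T_{F_0}D$. Inside it choose an $R$-stable complement $N$ to the image of $\fz$. Then
\[\dim D=\dim Z-\dim R+\dim N.\]
Consider the map $\Psi\colon Z\times N\to D$ given by $\Psi(z,\xi)=z\exp(\xi)F_0$. It sends $(Z\cap U)\times N_+$ into $U\cdot F_0$. The differential of this restriction at the origin has image $(T_{F_0}D)_+$, which is the tangent space of $U\cdot F_0$. Hence $\Psi(Z\times N_+)$ is dense in $Z\cdot U\cdot F_0$. Moreover, $\Psi$ is constant on the orbits of the free action $(z,\xi)\mapsto(zr^{-1},r\xi)$ of $R$. Therefore
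\[\dim(Z\cdot U\cdot F_0)\leq\dim Z-\dim R+\dim(R\cdot N_+),\]
and so $c(\mu)\geq\codim_N(R\cdot N_+)$. It follows that
\[c(\mu)\geq\codim_{N'}(R\cdot N'_+)\]
for every quotient $N'$ of the $R$-module $N$.

By \eqref{e:inj} and complete reducibility, one such quotient is the sum of the $\fs_\delta$ with $\langle\delta,\mu\rangle<0$ and $\delta\notin\Delta$. Project it further onto the blocks $\on{Hom}(V_\alpha,V_\beta)$ with $(\alpha,\beta)\in\cE$. For $\on{SL}(V)$ these blocks are independent. For $\on{SO}(V)$ and $\on{Sp}(V)$, the blocks $(\alpha,\beta)$ and $(-\beta,-\alpha)$ determine each other, and there are no other relations because $\beta\neq-\alpha$. In all cases we obtain a quotient
\[N'=\bigoplus_{(\alpha,\beta)\in\cE'}\on{Hom}(V_\alpha,V_\beta),\qquad \cE'\subset\cE,\qquad \dim N'/N'_+\geq\frac12\sum_{\cE}P(\alpha,\beta).\]
The group $R$ acts on $N'$ through $\prod_{\alpha\in A}\on{GL}(V_\alpha)$. Hence $\dim(R\cdot N'_+)\leq\dim N'_++\sum_{\alpha\in A}m(\alpha)^2$.
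\end{proof}

\begin{proposition}\label{p:sorted}
If $c(\mu)\leq n$, then $\mu$ is $n$-sorted.
\end{proposition}

\begin{proof}
Take $A,B,y,M_0,M$ as in \eqref{e:sorted}. Let $e$ be the sum of $m(\alpha)m(\beta)$ over the adjacent pairs in $A\times B$. Lemma~\ref{l:slice}, applied to $A\cup B$, gives
\[\Inv_\mu(A,B)\leq2n+4yM+e.\]
To bound $e$ we may assume by symmetry that $m(A)\leq M_0$ and $m(B)\leq M$. Let $d(\beta)$ be the mass of the set of neighbours of $\beta$ in $A$. Two distinct elements of $A$ have common neighbours of mass at most $4y$, so
\[\sum_{\beta\in B}m(\beta)d(\beta)^2\leq4yM_0^2+ye.\]
By Cauchy--Schwarz, $e^2\leq M(4yM_0^2+ye)$. Hence $e\leq yM+2M_0\sqrt{yM}$.
\end{proof}

\part{Period maps}

\section{The complex period map}

\subsection{Ax--Schanuel}

We return to the notation of Section~\ref{ss:intro}. For a simple ideal $\fs\subset\fg_\C$, let $G_\fs$ be its adjoint group and $D_\fs$ the flag variety of conjugates of its Hodge filtration. Let $\Phi_\fs\colon\widetilde X\to D_\fs$ be the period map on the universal cover of $X(\C)$.

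There is a unique $\Q$-simple ideal $\fg(\fs)\subset\fg$ whose complexification contains $\fs$. We write $n(\fs)$ for the generic rank of the period map of $\fg(\fs)$. It bounds the rank of $\Phi_\fs$.

The following is \cite[Theorem~1.1]{BT}, applied to the product of $X$, $E$ and the flag varieties of the other simple ideals. It holds for any polarizable integral variation of Hodge structure on a smooth quasi-projective variety.

\begin{theorem}[Bakker--Tsimerman]\label{t:BT}
Let $E\subset D_\fs$ be an irreducible closed subvariety. If an irreducible analytic component of $\Phi_\fs^{-1}(E)$ has codimension less than $\codim E$, then its image in $X$ is not Zariski dense.
\end{theorem}

Call a closed subvariety $E\subset D_\fs$ {\em avoidable} if $g\Phi_\fs(\widetilde X)\cap E=\varnothing$ for all $g\in G_\fs$ outside a set of measure zero. The image of $\Phi_\fs$ lies in a countable union of submanifolds of dimension at most $n(\fs)$. So every $E$ of codimension greater than $n(\fs)$ is avoidable.

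\begin{lemma}\label{l:avoid}
If $E$ is avoidable, then no irreducible analytic component of $\Phi_\fs^{-1}(E)$ has Zariski dense image in $X$.
\end{lemma}

\begin{proof}
We may take $E$ irreducible, of codimension $c$. The set
\[\{(y,g)\in\widetilde X\times G_\fs: g\Phi_\fs(y)\in E\}\]
is a fibre bundle over $\widetilde X$ of pure dimension $\dim X+\dim G_\fs-c$. Its image in $G_\fs$ has measure zero. Hence every fibre of the projection to $G_\fs$ has dimension greater than $\dim X-c$ at each of its points. The fibre over the identity is $\Phi_\fs^{-1}(E)$, and Theorem~\ref{t:BT} applies.
\end{proof}

\subsection{Lower bounds for Hodge numbers}

Passing to a finite \'etale cover changes neither $\fg$ nor the numbers $n(\fs)$. We may therefore assume that the Zariski closure of the monodromy group is connected.

\begin{lemma}\label{l:nogaps}
The Hodge grading gives degree $0$ or $1$ to each simple root of $\fs$. In particular, an exceptional $\fs$ has level at most $29$, and for classical $\fs$ consecutive eigenvalues of $\mu$ on $V$ differ by $1$.
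\end{lemma}

\begin{proof}
Choose the simple roots to have nonnegative degree. If one had degree at least $2$, then $F^{-1}\fs$ would lie in the corresponding maximal parabolic subalgebra. By Griffiths transversality this subalgebra would be constant on $\widetilde X$, and so normalized by the monodromy. That contradicts the Zariski density of the monodromy in $G_\fs$. The highest root of an exceptional root system has height at most $29$.
\end{proof}

The next lemma is the reason that $\dim X$ does not appear in Theorem~\ref{t:main}.

\begin{lemma}\label{l:hodgebound}
If $\fs$ is classical, then all but at most three of its Hodge numbers are at least $n(\fs)$.
\end{lemma}

\begin{proof}
Omit the largest eigenvalue of $\mu$ and the two smallest. Any other eigenvalue $q$ has $F^{q+1}V\neq0$ and $\dim V/F^qV\geq2$. Consider the map
\[\pi\colon\{(y,e)\in\widetilde X\times V: e\in F_y^{q+1}V\}\longrightarrow V.\]
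By Griffiths transversality, its rank is everywhere at most $\dim F^qV$. This has two consequences for a nonzero $e\in F_y^{q+1}V$ and the subvariety $E_e=\{F\in D_\fs: e\in F^{q+1}V\}$.
\begin{enumerate}
\item The set $\Phi_\fs^{-1}(E_e)\cong\pi^{-1}(e)$ has dimension at least $\dim X-h^q$ at $y$.
\item The subvariety $E_e$ is avoidable. Indeed, the image of $\pi$ has dimension at most $\dim V-2$, while the orbit of $e$ under the classical group has dimension at least $\dim V-1$.
\end{enumerate}

Suppose that $h^q<n(\fs)$. Choose $y$ to be Hodge generic and such that the period map of $\fg(\fs)$ has rank $n(\fs)$ at $y$. By (1), there is an irreducible analytic germ $Y_0\subset\Phi_\fs^{-1}(E_e)$ through $y$ on which this period map is not constant. Let $Y$ be the smooth locus of the Zariski closure of the image of $Y_0$ in $X$.

The variety $Y$ is Hodge generic. By the normality theorem \cite{Andre}, its monodromy Lie algebra is an ideal of $\fg$. This ideal contains $\fg(\fs)$, for otherwise the theorem of the fixed part would make the period map of $\fg(\fs)$ constant on $Y$. So Lemma~\ref{l:avoid} applies to $Y$, $\fs$ and $E_e$. It says that $Y_0$ is not Zariski dense in $Y$, a contradiction.
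\end{proof}

\section{Frobenius and Galois representations}

Throughout this section, $\Sigma=\cX(\cO)$ is assumed Zariski dense. To {\em shrink} $\Sigma$ is to partition it into finitely many subsets and keep one that is Zariski dense.

We may enlarge $K$ and $S$ freely, and so we take $\cX$ smooth. A finite \'etale cover of $X_{\overline K}$ extends to $\cX$ after such an enlargement. By Hermite--Minkowski, the points of $\Sigma$ lift to it over a single number field. Hence we may again assume that the Zariski closure of the monodromy group is connected.

\subsection{Comparison of monodromy algebras}

For $x\in X(K)$, write $H_{\et,x}$ and $H_{\dR,x}$ for the $i$th geometric $p$-adic and de Rham cohomology of the fibre. Let $Y\subset X$ be a smooth geometrically connected $K$-subvariety containing $x$. Its algebraic monodromy group is reductive \cite{Deligne}, and so is the stabilizer of its invariant tensors. Using $\pi_1(Y_{\overline K})$-invariant tensors and horizontal tensors respectively, we obtain forms
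\[\fg^Y_{\et,x}\subset\on{End}H_{\et,x},\qquad\fg^Y_{\dR,x}\subset\on{End}H_{\dR,x}\]
of its Lie algebra. We omit the superscript when $Y=X$. After enlarging $K$, each simple ideal $\fs\subset\fg_\C$ comes from a horizontal subbundle of $\fg_{\dR}$ defined over $K$, which we also denote by $\fs$.

For $\tau\colon K\to\Q_p$, let $\mathbf D_\tau$ be Fontaine's de Rham functor at the corresponding place. We also apply it to representations with coefficients in $\Qpb$.

\begin{lemma}\label{l:compare}
We have $\mathbf D_\tau(\fg^Y_{\et,x})=\fg^Y_{\dR,x}\otimes_{K,\tau}\Q_p$.
\end{lemma}

\begin{proof}
By the K\"unneth formula and Poincar\'e duality, every tensor space is, up to a Tate twist, a summand of the cohomology of a power of the fibre. Its invariant tensors are the image of the cohomology of a smooth projective compactification of the corresponding fibre power of the family over $Y$ \cite{Deligne}. This description is valid in both realizations. The comparison isomorphism \cite{Tsuji} is functorial and multiplicative, so it matches the two spaces of invariant tensors, and hence their annihilators.
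\end{proof}

\begin{lemma}\label{l:samerank}
There is a dense open $X^\circ\subset X$ with the following property. Let $x\in X^\circ(K)$, let $\fe$ be a Galois-stable simple ideal of $\fg_{\et,x}\otimes\Qpb$, and let $\tau,\tau'\colon K\to\Q_p$. Let $\fs$ and $\fs'$ be the simple ideals with fibres $\mathbf D_\tau(\fe)$ and $\mathbf D_{\tau'}(\fe)$. Then $\fs\cong\fs'$ as Lie algebras, and $n(\fs)=n(\fs')$.
\end{lemma}

\begin{proof}
Both ideals are forms of $\fe$. Let $X^\circ$ be the locus where the period maps of all the $\Q$-simple ideals have their generic rank. Let $Y\subset X^\circ$ be the connected component through $x$ of the fibre of the period map of $\fg(\fs)$. It is algebraic \cite{CDK}, and smooth of codimension $n(\fs)$. It is defined over $K$, being the leaf through $x$ of a foliation defined over $K$.

The monodromy of $Y$ on $\fg(\fs)$ preserves a lattice and a positive definite form, so it is finite. Thus $\fg^Y_{\dR,x}$ projects to zero in $\fs$. Applying Lemma~\ref{l:compare} at $\tau$ and then at $\tau'$, we find that $\fg^Y_{\et,x}$ projects to zero in $\fe$ and that $\fg^Y_{\dR,x}$ projects to zero in $\fs'$. The Betti monodromy algebra of $Y$ is defined over $\Q$, so it projects to zero in all of $\fg(\fs')$. By the theorem of the fixed part, the period map of $\fg(\fs')$ is constant on $Y$. Hence $n(\fs')\leq n(\fs)$, and symmetry gives equality.
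\end{proof}

\subsection{Choice of a prime}\label{ss:prime}

Faltings's lemma \cite{Faltings} says that there are only finitely many semisimple $\ell$-adic representations of $G_K$ of a given dimension that are unramified outside a given finite set and pure of a given weight with integral Frobenius polynomials. Apply it for one prime $\ell$ and shrink $\Sigma$. All points of $\Sigma$ then have the same Frobenius polynomials. By Chebotarev's theorem, for every $p$ the semisimplification of $H_{\et,x}$ is independent of $x\in\Sigma$. Let $\widetilde H_p$ be the Zariski closure of its Galois image.

We use two results of Serre on such compatible systems \cite{SerreRibet}; see also \cite{LP}.
\begin{enumerate}
\item The rank of $\widetilde H_p$ and the kernel of $G_K\to\pi_0(\widetilde H_p)$ are independent of $p$.
\item If these groups are connected, then at a set of places of density one the Frobenius eigenvalues generate a free abelian group whose rank is that of $\widetilde H_p$.
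\end{enumerate}
Enlarge $K$ so that it is Galois over $\Q$ and the groups $\widetilde H_p$ are connected. Fix an odd prime $p$ that is invertible nowhere above itself in $\cO$, splits completely in $K$, and has all the places above it in the set given by (2). In other words, the places above $p$ lie outside $S$, have degree one, and have generic Frobenius.

The Zariski closure of the Galois image on $H_{\et,x}$ is an extension of $\widetilde H_p$ by a unipotent group, so it is connected. It therefore preserves every simple ideal of $\fg_{\et,x}\otimes\Qpb$ and acts on it by inner automorphisms.

\subsection{The $p$-adic periods of integral points}

\begin{proposition}\label{p:arithmetic}
Let $\fs$ be a classical simple ideal with $\dim V>8$. Over $\Qpb$ there are $H$, $T$ and $\lambda$ as in Section~\ref{ss:data}, and cocharacters $\mu,\mu'$ of $T$, such that:
\begin{enumerate}
\item up to isomorphism of graded Lie algebras, $\mu$ gives the Hodge grading of $\fs$, and $\mu'$ gives that of a simple ideal $\fs'\cong\fs$;
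\item $\langle\chi,\mu\rangle=-\langle\chi,\mu'\rangle$ for every character $\chi$ of $H$;
\item $c(\mu)\leq n(\fs)$ and $c(\mu')\leq n(\fs)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work in the adjoint group $G_\fs$ over $\Qpb$. At the end we take the identity components of the preimages in the classical group, which affects none of the assertions.

Fix $\tau\colon K\to\Q_p$ and an isomorphism $\iota\colon\Qpb\cong\C$ such that $\iota\tau$ is the given embedding of $K$. Define $\tau'$ by requiring $\iota\tau'$ to be the complex conjugate embedding. For $x\in\Sigma$, let $\fe_x$ be the simple ideal with $\mathbf D_\tau(\fe_x)=\fs_x$. Shrink $\Sigma$ so that it lies in $X^\circ$ and so that $\mathbf D_{\tau'}(\fe_x)=\fs'_x$ for a fixed $\fs'$. By Lemma~\ref{l:samerank}, $\fs'\cong\fs$ and $n(\fs')=n(\fs)$.

\smallskip
{\em Semisimplification.} The action on $\fe_x$ gives $\rho_x\colon G_K\to G_\fs(\Qpb)$. Choose a parabolic subgroup minimal among those containing the image, and project to a Levi factor. The resulting homomorphism has reductive Zariski closure, and its adjoint representation is the semisimplification of $\fe_x$. It therefore factors through $\widetilde H_p$, and its adjoint representation is one of finitely many.

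Up to conjugacy, there are only finitely many homomorphisms $\widetilde H_p\to G_\fs$ with a given adjoint representation. This follows from Richardson's tangent space argument \cite{Richardson}, since $\widetilde H_p$ is reductive. After shrinking $\Sigma$ and conjugating, we may assume that the projection is a fixed $\rho$. Its Zariski closure $H$ is a quotient of $\widetilde H_p$.

The parabolic subgroup is defined by a cocharacter centralizing $H$, which can be conjugated into a fixed maximal torus of the centralizer of $H$. This leaves finitely many parabolic subgroups and Levi factors. Shrinking once more, we obtain one $\lambda$ such that every $\rho_x$ takes values in $H\ltimes U$ and projects to $\rho$.

\smallskip
{\em Frobenius and the Hodge filtration.} All of these representations are crystalline at the places above $p$. So $\mathbf D_\tau$ is a fibre functor on the representations of $H$, equipped with a linear Frobenius automorphism and an exact tensor filtration. Identify it with the forgetful functor. We obtain an element $\varphi\in H$ and a filtration $F$ split by a cocharacter of $H$ \cite{Saavedra}.

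The same construction applies to $\widetilde H_p$. By Katz--Messing \cite{KatzMessing}, the crystalline and $\ell$-adic Frobenius polynomials agree. Our choice of $p$ thus ensures that the semisimple part of Frobenius generates a dense subgroup of a maximal torus of $\widetilde H_p$. Hence the semisimple part $\varphi_s$ generates a dense subgroup of a maximal torus $T$ of $H$. Choose a cocharacter $\mu$ of $T$ with $F\in H\cdot F_\mu$. At $\tau'$ we obtain $\mu'$ in the same way, after conjugating in $H$ to get the same torus $T$. This proves (1).

For a character $\chi$ of $H$, the character $\chi\circ\rho$ is Hodge--Tate, and so comes from an algebraic Hecke character \cite{SerreAbelian}. It has weight zero, because it occurs in a tensor power of the adjoint representation. Its Hodge--Tate weights at $\tau$ and $\tau'$ therefore sum to zero. This proves (2).

Now apply the construction to the Zariski closure of $\rho_x$, choosing the identification of fibre functors to lift the one for $H$. The resulting Frobenius element and filtration belong to $H\ltimes U$ and project to $\varphi$ and $F$. Every semisimple element and every cocharacter of $H\ltimes U$ is $U$-conjugate to its projection. We conclude that
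\begin{equation}\label{e:local}
(\fs_x,\varphi_{x,s},F_x)\cong(\fs,\varphi_s,u_xF)\quad\text{for some }u_x\in U,
\end{equation}
as Lie algebras over $\Qpb$ with an automorphism and a filtration.

\smallskip
{\em Parallel transport.} Shrink $\Sigma$ into the residue class at $\tau$ of a point $x_0\in\Sigma$. The Gauss--Manin connection identifies $\fs_x$ with $\fs_{x_0}$, compatibly with Frobenius \cite{BO}. The transported Hodge filtration defines an analytic map $\Phi_p$ from the closed polydisc of radius $|p|$ around $x_0$ to the flag variety; see \cite[Section~3]{LV}.

The isomorphisms $(\fs,\varphi_s)\cong(\fs_{x_0},\varphi_{x_0,s})$ form finitely many orbits under $Z$. By \eqref{e:local}, after shrinking $\Sigma$ we have $\Phi_p(\Sigma)\subset E$, where $E$ is the image of $\overline{Z\cdot U\cdot F}$ under one such isomorphism. In particular $\codim E\geq c(\mu)$.

The affinoid space $\Phi_p^{-1}(E)$ has finitely many irreducible components. One of them contains a Zariski dense subset of $\Sigma$; let $x_1$ belong to that subset. An algebraic function that vanishes on the formal germ of $\Phi_p^{-1}(E)$ at $x_1$ vanishes on this component, and so is zero.

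The formal period map at $x_1$ is defined over $K$, and $\iota$ carries it to the Taylor series of $\Phi_\fs$. Hence the complex analytic germ of $\Phi_\fs^{-1}(\iota E)$ at $x_1$ is Zariski dense in $X$, and so is one of its finitely many components. By Lemma~\ref{l:avoid}, $\iota E$ is not avoidable. Thus $c(\mu)\leq\codim E\leq n(\fs)$.

The same argument applies at $\tau'$, using an isomorphism $\Qpb\cong\C$ that carries $\tau'$ to the given embedding of $K$. It gives $c(\mu')\leq n(\fs')=n(\fs)$.
\end{proof}

\part{Integral points}

\section{Non-density}

\subsection{Proof of the main theorem}\label{ss:proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
For \eqref{i:dyadic}, we may assume that $\dim V>8$, that $x\geq1$, and that at least four Hodge numbers lie in $[x,2x)$. Then $n(\fs)<2x$ by Lemma~\ref{l:hodgebound}.

Take the data given by Proposition~\ref{p:arithmetic} and form the weight system of Section~\ref{ss:data}. By Proposition~\ref{p:sorted}, both $\mu$ and $\mu'$ are $n(\fs)$-sorted. The $W$-average of a weight is a rational character of $H$, so $\overline{\mu'}=-\overline\mu$. Both gradings have level at most $L$, so the eigenvalues of each on $V$ lie in an interval of length $\ell=2L+2$. Those of $\mu$ are congruent modulo $\Z$ by Lemma~\ref{l:nogaps}. An automorphism of $\fs$ carries $V$ to $V$ or to its dual, so the masses of the fibres of $\mu$ are the Hodge numbers of $\fs$. Proposition~\ref{p:comb} now gives \eqref{i:dyadic}.

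For \eqref{i:max}, put $r=\dim V$. There are at most $\ell$ Hodge numbers, so those smaller than $r/(2\ell)$ sum to at most $r/2$. The others lie in $O(\log\ell)$ dyadic intervals. By \eqref{i:dyadic} there are $O(\log^3\ell)$ of them, and their sum is at least $r/2$.

For \eqref{i:level}, Lemma~\ref{l:nogaps} allows us to assume that $\fs$ is classical. Replace $\fs$ by an isomorphic ideal of level $L$. By the same lemma it has at least $L+1$ nonzero Hodge numbers. They lie in $O(\log d)$ dyadic intervals. So \eqref{i:dyadic} gives $L\ll\log d\cdot\log^2(L+2)$, which implies \eqref{i:level}.
\end{proof}

\subsection{The closure of the integral points}

\begin{proof}[Proof of Corollary~\ref{c:components}]
Let $Y$ be an irreducible component. Its rational points are dense, so it is geometrically irreducible. A projective desingularization $Y'\to Y$ extends, after enlarging $S$, to a scheme proper over $\cX$. The integral points of $Y$ outside a proper closed subset lift to integral points of this model. Theorem~\ref{t:main} therefore applies to $Y'$.
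\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:strong}]
We may take $C$ so large that the conclusions of Theorem~\ref{t:main} are automatic when $L\leq2$. The variation then has level at least three. By \cite[Theorem~1.5]{BKU}, for a variation of level at least three with simple adjoint generic Mumford--Tate group, the strict special subvarieties of positive period dimension lie in a finite union of strict special subvarieties. Let $E$ be this union.

Let $Y$ be a positive-dimensional component of the Zariski closure of $\cX(\cO')$. The period map is not constant on $Y$, so its monodromy algebra is nonzero. If $Y$ were Hodge generic, this algebra would be an ideal of $\fg$ \cite{Andre}, and hence equal to $\fg$. That would contradict Corollary~\ref{c:components}. So $Y$ lies in a strict special subvariety of positive period dimension, and $Y\subset E$.
\end{proof}

\begin{example}
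To compare our hypothesis with that of \cite{LV}, consider smooth hypersurfaces of degree $e\geq3$ in $\mathbb P^{n+1}$, with $n$ large. The monodromy algebra is orthogonal or symplectic \cite{Beauville}, the space $V$ is the primitive cohomology, and $L\leq n$. The Hodge numbers count the tuples in $\{1,\dots,e-1\}^{n+2}$ whose sum is a given multiple of $e$, and $\dim V\geq(e-1)^{n+2}/(2e)$.

A sum of $n+2$ independent uniform variables on $\{1,\dots,e-1\}$ takes each value with probability $O(1/(e\sqrt n))$. Hence $\max h^q=O(\dim V/\sqrt n)$, uniformly in $e$. For $n$ beyond an absolute constant this violates Theorem~\ref{t:main}\eqref{i:max}. So the integral points are not Zariski dense, for every degree $e\geq3$ and over every number field.
\end{example}

\begin{thebibliography}{99}

\bibitem{Andre} Y.~Andr\'e. Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part. {\em Compositio Math.}, 82:1--24, 1992.

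\bibitem{BT} B.~Bakker and J.~Tsimerman. The Ax--Schanuel conjecture for variations of Hodge structures. {\em Invent. Math.}, 217:77--94, 2019.

\bibitem{BKU2} G.~Baldi, B.~Klingler, and E.~Ullmo. On the geometric Zilber--Pink theorem and the Lawrence--Venkatesh method. {\em Expo. Math.}, 41, 2023.

\bibitem{BKU} G.~Baldi, B.~Klingler, and E.~Ullmo. On the distribution of the Hodge locus. {\em Invent. Math.}, 235:441--487, 2024.

\bibitem{Beauville} A.~Beauville. Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes. In Lecture Notes in Math. 1194, pages 8--18. Springer, 1986.

\bibitem{BO} P.~Berthelot and A.~Ogus. $F$-isocrystals and de Rham cohomology. I. {\em Invent. Math.}, 72:159--199, 1983.

\bibitem{Besser} A.~Besser. Coleman integration using the Tannakian formalism. {\em Math. Ann.}, 322:19--48, 2002.

\bibitem{CDK} E.~Cattani, P.~Deligne, and A.~Kaplan. On the locus of Hodge classes. {\em J. Amer. Math. Soc.}, 8:483--506, 1995.

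\bibitem{Coleman} R.~F. Coleman. Torsion points on curves and $p$-adic abelian integrals. {\em Ann. of Math. (2)}, 121:111--168, 1985.

\bibitem{Deligne} P.~Deligne. Th\'eorie de Hodge. II. {\em Publ. Math. IH\'ES}, 40:5--57, 1971.

\bibitem{Faltings} G.~Faltings. Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern. {\em Invent. Math.}, 73:349--366, 1983.

\bibitem{KL} E.~Katz and D.~Litt. $p$-adic iterated integration and the Frobenius and monodromy operators on semistable curves. arXiv preprint, 2022.

\bibitem{KatzMessing} N.~M. Katz and W.~Messing. Some consequences of the Riemann hypothesis for varieties over finite fields. {\em Invent. Math.}, 23:73--77, 1974.

\bibitem{Khelifa} N.~Khelifa. Variations of Hodge structures of maximal dimension. arXiv preprint, 2024.

\bibitem{Kim} M.~Kim. The motivic fundamental group of $\mathbb P^1\setminus\{0,1,\infty\}$ and the theorem of Siegel. {\em Invent. Math.}, 161:629--656, 2005.

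\bibitem{KST} T.~K\H{o}v\'ari, V.~T. S\'os, and P.~Tur\'an. On a problem of K. Zarankiewicz. {\em Colloq. Math.}, 3:50--57, 1954.

\bibitem{KM} T.~Kr\"amer and M.~Maculan. Arithmetic finiteness of very irregular varieties. arXiv preprint, 2023.

\bibitem{LP} M.~Larsen and R.~Pink. On $\ell$-independence of algebraic monodromy groups in compatible systems of representations. {\em Invent. Math.}, 107:603--636, 1992.

\bibitem{LS} B.~Lawrence and W.~Sawin. The Shafarevich conjecture for hypersurfaces in abelian varieties. arXiv:2004.09046.

\bibitem{LV} B.~Lawrence and A.~Venkatesh. Diophantine problems and $p$-adic period mappings. {\em Invent. Math.}, 221:893--999, 2020.

\bibitem{Luna} D.~Luna. Slices \'etales. {\em M\'em. Soc. Math. France}, 33:81--105, 1973.

\bibitem{Richardson} R.~W. Richardson. Conjugacy classes in Lie algebras and algebraic groups. {\em Ann. of Math. (2)}, 86:1--15, 1967.

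\bibitem{Saavedra} N.~Saavedra Rivano. {\em Cat\'egories tannakiennes}. Lecture Notes in Math. 265. Springer, 1972.

\bibitem{SerreAbelian} J.-P. Serre. {\em Abelian $\ell$-adic representations and elliptic curves}. Benjamin, 1968.

\bibitem{SerreRibet} J.-P. Serre. Lettres \`a Ken Ribet du 1/1/1981 et du 29/1/1981. In {\em \OE uvres IV}. Springer, 2000.

\bibitem{Tsuji} T.~Tsuji. $p$-adic \'etale cohomology and crystalline cohomology in the semi-stable reduction case. {\em Invent. Math.}, 137:233--411, 1999.

\bibitem{Zehavi} S.~Zehavi. The Chabauty--Kim dimension inequality via noncommutative Iwasawa theory. arXiv:2611.18218, 2026.

\end{thebibliography}
\end{document}
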